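\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\newcommand{\topic}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Optimal propagation of chaos for the viscous vortex model]
{Optimal propagation of chaos for the 2D viscous vortex model, uniformly in time and in the initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
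We study the system of $N$ Brownian point vortices which approximates the Navier-Stokes equation on the whole plane, with bounded circulations of both signs. For i.i.d.\ initial data, we prove that the relative entropy between the law of $k$ vortices and the $k$-th tensor power of the limit law is at most $Ck^2/N^2$. This rate is optimal. It holds for every positive viscosity, and $C$ depends neither on time nor on the initial law, of which we require no density, entropy or moment. We also obtain propagation of chaos for the trajectories when the initial data are merely chaotic, with an arbitrary finite measure as limit vorticity.

The proof combines a stability estimate for the linearized vorticity equation which depends only on the mass of the solution, a bound on the R\'enyi divergence of the whole system, and a new way to control the singularity of the kernel in the hierarchy of marginals.
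\end{abstract}

\maketitle

\section{Introduction}

\topic{The particle system.}
Fix $\nu>0$ and $A>0$. We consider $N\ge2$ vortices with constant circulations $m_i/N$, where $|m_i|\le A$. Their positions solve
\begin{equation}\label{ps}
X_i(t)=X_i(0)+\frac1N\sum_{j\ne i}m_j\int_0^tK(X_i(s)-X_j(s))\,ds+\sqrt{2\nu}\,B_i(t),
\end{equation}
where $K(x)=x^\perp/|x|^2$ and the $B_i$ are independent planar Brownian motions, independent of the initial data. We always assume that the initial positions are a.s.\ distinct. By Osada's theorem \cite{O1} the vortices then never meet, and \eqref{ps} has a unique strong solution.

\topic{The vorticity equation.}
For large $N$, the empirical vorticity $W_t=N^{-1}\sum_i m_i\delta_{X_i(t)}$ should be close to a solution of
\begin{equation}\label{NS}
\partial_tw+u\cdot\nabla w=\nu\Delta w,\qquad u=K*w,
\end{equation}
and the vortices should behave like independent solutions of
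\begin{equation}\label{sde}
dX(t)=u_t(X(t))\,dt+\sqrt{2\nu}\,dB(t).
\end{equation}

\topic{Main result.}
Fournier, Hauray and Mischler \cite{FHM} proved this for every $\nu>0$, without a rate and on bounded time intervals. They assume that the initial data are chaotic, with i.i.d.\ circulations, bounded entropy per particle and a bounded moment. We remove these three assumptions (Theorem \ref{th:paths}), and for i.i.d.\ data we obtain the optimal rate. Let $G^N_{t,k}$ be the law of $(m_i,X_i(t))_{i\le k}$ and $g_t$ the law of the limit vortex. Theorem \ref{th:main} states that
\begin{equation}\label{main}
\sup_{t\ge0}H\big(G^N_{t,k}\,\big|\,g_t^{\otimes k}\big)\le C\,\frac{k^2}{N^2},\qquad 1\le k\le N,
\end{equation}
where $H$ is the relative entropy and $C$ depends only on $A/\nu$.

\topic{An overview of the proof.}
The model is invariant under parabolic scaling, so all the dyadic time intervals $[2^n,2^{n+1}]$, $n\in\mathbb Z$, play the same role. A Gronwall argument would lose a constant factor on each of them. We avoid this loss as follows.

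\begin{itemize}
\item[(1)] We treat the initial position of a vortex as a label, like its circulation. Given its label, a limit vortex is almost Gaussian and satisfies a logarithmic Sobolev inequality with constant $Ct$. The dissipation of relative entropy thus becomes a damping term, which absorbs the short range part of the interaction.
\item[(2)] The long range part is governed by \eqref{NS} linearized around $w$. We show that this linear equation is stable, with constants depending only on the mass of $w$. Two successive blow-up arguments reduce the question to the Oseen vortex.
\item[(3)] With an exponential bound on the probability of leaving the linear regime, (1) and (2) bound the density of the whole system, relative to the limit product law, in some $L^p$ with $p>1$.
\item[(4)] We finally use the hierarchy of the relative entropies of the marginals. The kernel makes the Fisher information of the next marginal appear, with a constant that is not small. We observe that this constant can be taken small unless a fixed fraction of the vortices gathers in a small disc, which is exponentially unlikely.
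\end{itemize}

\topic{Already known results.}
The first convergence results for \eqref{ps} are due to Osada \cite{O2}. M\'el\'eard \cite{Me} considered measure initial data with a cut-off kernel. The Fisher information method of \cite{FHM} was extended to unbounded weights in \cite{WZZ}.

Jabin and Wang \cite{JW} bounded the relative entropy of the whole system on the torus, for smooth positive data. This gives the rate $k/N$ in \eqref{main} on bounded time intervals. Guillin, Le Bris and Monmarch\'e \cite{GLM} made the bound uniform in time. On the plane, Feng and Wang \cite{FW1,FW2} obtained it for data with a Gaussian upper bound and pointwise bounds on two derivatives of $\log g_0$. In \cite{FW2} the circulations are general and the constant grows polynomially in time. For equal circulations, uniform bounds on the plane are proved in \cite{MRW} under confinement, and in \cite{RS} under decay assumptions on the Hessian of the logarithmic density.

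The rate $k^2/N^2$ was discovered by Lacker \cite{La} for regular kernels. For vortices, the closest results to ours are those of S.~Wang \cite{Wa} on the torus and of Feng and Wang \cite{FW2} on the plane. Both obtain this rate for smooth data and \emph{large viscosity}, uniformly in time in \cite{Wa} and with polynomial growth in \cite{FW2}. For arbitrary viscosity, \cite{Wa} obtains the order $N^{-2}$ for fixed $k$ and short times, and leaves open whether the restriction can be lifted. R\'enyi divergences have been used for regular interactions in \cite{HR,Zh}.

We borrow several ideas. The entropy hierarchy is that of \cite{La}, in the form with Fisher informations introduced in \cite{Wa}. Time-uniform logarithmic Sobolev inequalities are used in \cite{GLM,MRW,RS}, and the linearized equation is used for long times in \cite{DT}. The cancellation around the Oseen vortex is due to Gallay and Wayne \cite{GW}, and the blow-up technique is in the spirit of \cite{Si}. Proposition \ref{prop:ld} is an exponential version of the compactness argument of \cite{FHM}; see \cite{CG} for large deviations on the torus.

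\topic{Limitations.}
The constant in \eqref{main} comes from compactness arguments, and we do not know how it grows with $A/\nu$. The circulations must be bounded. Our rates concern the laws at fixed times, and the convergence of the trajectories remains qualitative.

\section{Statement of the main results}

\subsection{Notation}
We write $H(\mu|\rho)=\int\log(d\mu/d\rho)\,d\mu$ and $I(\mu|\rho)=\int|\nabla\log(d\mu/d\rho)|^2d\mu$. These are not divided by the number of particles, and gradients act on current positions only. The \emph{entropy inequality} is $\E_\mu f\le H(\mu|\rho)+\log\E_\rho e^f$. Let $\Gamma_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$. Vague convergence is tested against $C_0$, the continuous functions vanishing at infinity. For a finite measure $\eta$ on $\R^2$, set
\[
\|\eta\|_{(t)}^2=\sqrt t\int_{\R^2}\frac{|\hat\eta(\xi)|^2}{|\xi|\,(1+t|\xi|^2)^2}\,d\xi .
\]
Let $\HH$ be the Hilbert space with norm $\|\cdot\|_{(1)}$. It contains $\delta_x$ and $\nabla\delta_x$. So its dual, in which Schwartz functions are dense, embeds in $C^1_b$.

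\subsection{The Navier-Stokes equation}
We use the following known facts. Existence and smoothing are proved in \cite{GMO} and \cite[Chapter 2]{GGS}, uniqueness in \cite{GG}, and (iii) in \cite{GW}.

\begin{thm}\label{th:NS}
Let $w_0$ be a signed measure with $|w_0|(\R^2)\le A$.

(i) Equation \eqref{NS} has a mild solution $w\in C((0,\infty),L^1\cap L^\infty)$ with $\|w_t\|_1\le A$ and $w_t\to w_0$ vaguely as $t\to0$. On any interval $(0,T)$, it is the only mild solution in $C((0,T),L^1\cap L^\infty)$ which is bounded in $L^1$ and has this trace.

(ii) For $j\ge0$ and $q\in[1,\infty]$, with constants depending only on $j,A,\nu$,
\begin{equation}\label{smooth}
\|\nabla^jw_t\|_q\le C_jt^{-j/2-1+1/q},\qquad\|\nabla^ju_t\|_\infty\le C_jt^{-(1+j)/2}.
\end{equation}

(iii) As $t\to\infty$, $\|w_t-w_0(\R^2)\Gamma_{\nu t}\|_1\to0$.
\end{thm}

Set $T\varphi(x,y)=K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))$, so that $|T\varphi|\le\|\nabla^2\varphi\|_\infty$. Since $K$ is odd, we have the classical symmetrized formulation
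\begin{equation}\label{weak}
\frac d{dt}\la w_t,\varphi\ra=\nu\la w_t,\Delta\varphi\ra+\frac12\la w_t\otimes w_t,T\varphi\ra .
\end{equation}
By \eqref{smooth}, these solutions form a compact set for the locally uniform convergence of $(w,u)$ on $(0,\infty)\times\R^2$. By \eqref{weak} and uniqueness, $(w,u)$ depends continuously on $w_0$ for the vague topology.

\begin{prop}\label{prop:sde}
For every $a\in\R^2$, equation \eqref{sde} has a solution with $X(0)=a$. Its law is unique and depends continuously on $(a,w_0)$. The density $\rho^a_t$ of $X(t)$ satisfies $w_t=\int\rho^a_t\,w_0(da)$.
\end{prop}

Given a probability measure $g_0$ on $[-A,A]\times\R^2$, put $w_0=\int m\,g_0(dm,\cdot)$ and solve \eqref{sde} with $(m,X(0))$ of law $g_0$. We call $(m,X)$ the \emph{nonlinear process} and $g_t$ the law of $(m,X(t))$. Then $w_t=\int m\,g_t(dm,\cdot)$. By uniqueness, this is the process of \cite{FHM} when the latter is defined.

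\subsection{The results of propagation of chaos}

\begin{thm}\label{th:main}
There is a constant $C$, depending only on $A/\nu$, with the following property. Let $g_0$ be any probability measure on $[-A,A]\times\R^2$ whose spatial marginal has no atom, and let $(m_i,X_i(0))_{i\le N}$ be i.i.d.\ with law $g_0$. Then \eqref{main} holds.
\end{thm}

By Pinsker's inequality, the $k$-particle vorticity
\[
w^N_{t,k}=\int m_1\cdots m_k\,G^N_{t,k}(dm_1,\cdot\,,\dots,dm_k,\cdot)
\]
satisfies $\|w^N_{t,k}-w_t^{\otimes k}\|_1\le CA^kk/N$ for all $t>0$.

\begin{rk}
Atoms are excluded only so that \eqref{ps} is defined. If $g_0$ has atoms, approximate it by atomless laws. Every weak limit point of the corresponding $N$-particle laws satisfies \eqref{main}, by Proposition \ref{prop:sde} and the lower semicontinuity of $H$.
\end{rk}

The rate is optimal in both $k$ and $N$.

\begin{prop}\label{prop:opt}
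Let $\nu>0$, let $m_i=1$, and let the $X_i(0)$ be i.i.d.\ centered Gaussian with covariance $\mathrm{diag}(2,1)$. There are $t,c>0$ such that $H(G^N_{t,k}|g_t^{\otimes k})\ge ck^2/N^2$ for all large $N$ and all $2\le k\le N$.
\end{prop}

The next result concerns the whole system, and covers every deterministic initial configuration. We call $\ell_i=(m_i,a_i)$, with $a_i=X_i(0)$, the \emph{label} of the $i$-th vortex.

\begin{thm}\label{th:global}
There are $p>1$ and $c,C>0$, depending only on $A/\nu$, with the following property. Let the labels be independent, with laws $r_1,\dots,r_N$, and let $w$ be the solution of \eqref{NS} with $w_0=\E W_0$. Let $F_t$ be the law of $(\ell_i,X_i(t))_{i\le N}$, and let $R_t=\bigotimes_i r_i(d\ell_i)\rho^{a_i}_t(x_i)dx_i$. Then for all $t>0$,
\[
\int\Big(\frac{dF_t}{dR_t}\Big)^pdR_t\le C,\qquad\E\exp\big(cN\|W_t-w_t\|_{(\nu t)}^2\big)\le C .
\]
\end{thm}

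Finally, we extend the main theorem of \cite{FHM}.

\begin{thm}\label{th:paths}
Let $g_0$ be any probability measure on $[-A,A]\times\R^2$. Assume that $N^{-1}\sum_i\delta_{(m_i,X_i(0))}\to g_0$ weakly, in probability. Then $N^{-1}\sum_i\delta_{(m_i,X_i)}$ converges in probability to the law of the nonlinear process on $[-A,A]\times C([0,\infty),\R^2)$. If the initial data are exchangeable, then also $w^N_{t,k}\to w_t^{\otimes k}$ in $L^1$ for all $t>0$ and $k\ge1$.
\end{thm}

\subsection{Plan of the proof}
Section \ref{sec:prel} collects functional inequalities and Section \ref{sec:lin} deals with the linearized equation. Section \ref{sec:apriori} contains a priori estimates for the vortices. We study the whole system in Section \ref{sec:renyi} and its marginals in Section \ref{sec:marg}, and we conclude in Section \ref{sec:concl}.

A time change reduces everything to $\nu=1$, with $A/\nu$ in place of $A$. From now on $\nu=1$, and $c,C$ denote positive constants depending only on $A$, unless a subscript says otherwise. The scaling $X(\cdot)\mapsto X(t\,\cdot)/\sqrt t$ preserves all our assumptions. We therefore prove most estimates at time $1$, where we drop the time index. A quantity defined at time $1$ is defined at time $t$ through this scaling. Finally, for constants $\alpha>0$ and $\beta$,
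\begin{equation}\label{ode}
\text{if $y$ is bounded on $(0,\infty)$ and }ty'\le-\alpha y+\beta,\text{ then }y\le\beta/\alpha .
\end{equation}
To see this, integrate the derivative of $t^\alpha(y-\beta/\alpha)$ from $0$.

\section{Entropy, Fisher information and concentration}\label{sec:prel}

\begin{lem}\label{lem:gauss}
Let $b$ be a smooth divergence free field on $(0,\infty)\times\R^d$ with $\sqrt t\,|b|+t|\nabla b|\le C_b$. Let $dX=b_t(X)dt+\sqrt2\,dB$ with $X(0)=0$, and let $\rho_t$ be the density of $X(t)$. For every $\theta>0$ there is $C_\theta$, depending only on $\theta,d,C_b$, such that
\[
\Big|\log\rho_1(y)+\frac{|y|^2}4\Big|\le\theta|y|^2+C_\theta,\qquad\Big|\nabla\log\rho_1(y)+\frac y2\Big|\le\theta|y|+C_\theta .
\]
\end{lem}

\begin{proof}
Here constants depend on $d$ and $C_b$, and $\Gamma$ is the heat kernel of $\R^d$. Let $\tau\le1/2$. By Aronson's bounds for bounded drifts \cite{Ar}, the transition density from time $1-\tau$ to time $1$ lies between $c\Gamma_{c\tau}$ and $C\Gamma_{C\tau}$. Also $|X(1-\tau)-\sqrt2B(1-\tau)|\le2C_b$. Hence
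\[
c_\tau\Gamma_{1-\tau+c\tau/2}\le\rho_1\le C_\tau\Gamma_{1-\tau+2C\tau},
\]
which gives the first estimate for small $\tau$.

Since $\dv b=0$, we have $\rho_1(y)=\E\rho_{1-\tau}(Y_\tau)$, where $dY_r=-b_{1-r}(Y_r)dr+\sqrt2\,dB_r$ and $Y_0=y$. Let $\Prob^*$ have density $\rho_{1-\tau}(Y_\tau)/\rho_1(y)$, and let
\[
e=H(\Prob^*|\Prob)=\E^*\log\rho_{1-\tau}(Y_\tau)-\log\rho_1(y)\le C(1+|y|^2).
\]
The Bismut formula \cite{EL} reads
\[
\nabla\log\rho_1(y)=\frac1{\sqrt2\,\tau}\,\E^*\int_0^\tau(\nabla_yY_r)^TdB_r,\qquad|\nabla_yY_r-\mathrm{Id}|\le C\tau .
\]
By the entropy inequality, $|\E^*M_\tau|^2\le2ve$ for any real continuous $\Prob$-martingale starting from $0$ with bracket at most $v$. So $q=\sqrt2\,\E^*B_\tau$ satisfies
\[
|q|^2\le4\tau e,\qquad|\nabla\log\rho_1(y)-q/2\tau|\le C\sqrt\tau\,(1+|y|).
\]
Now $\E^*Y_\tau=y+q+O(1)$. The first estimate with $\theta=\tau^2$, at times $1$ and $1-\tau$, and Jensen's inequality give
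\[
\frac{|q|^2}{4\tau}\le e\le-\frac{|y+q|^2}{4(1-\tau)}+\frac{|y|^2}4+C\tau^2|y|^2+C_\tau .
\]
This is the same as $|q+\tau y|^2\le4\tau(1-\tau)(C\tau^2|y|^2+C_\tau)$. Therefore $|\nabla\log\rho_1(y)+y/2|\le C\sqrt\tau\,|y|+C_\tau$, and we take $\tau$ small.
\end{proof}

\begin{lem}\label{lem:func}
Let $\rho$ be the density at time $1$ of a solution of \eqref{sde} starting from a point. Let $\mu$ be a probability density, $J=I(\mu|\rho)$ and $\psi=\sqrt\mu-\sqrt\rho$. Then
\[
\|\psi\|_{H^1}^2\le CJ,\qquad H(\mu|\rho)\le CJ,\qquad\|\mu-\rho\|_{H^{1/2}}\le C(J^{1/2}+J^{3/4}).
\]
\end{lem}

\begin{proof}
We may assume that the starting point is $0$. By Lemma \ref{lem:gauss} and \eqref{smooth}, we have $-y\cdot\nabla\log\rho\ge|y|^2/4-C$ and $|\nabla\log\rho|\le C(1+|y|)$, and $\rho$ is locally bounded above and below. Expanding $\int\dv(yf^2\rho)=0$ and using Young's inequality, we get
\[
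\int(1+|y|^2)f^2\rho\le C\int|\nabla f|^2\rho+C\int_{|y|\le C}f^2\rho .
\]
Subtract from $f$ its average on this disc and use the Poincar\'e inequality of the disc. This gives $\mathrm{Var}_\rho f\le C\int|\nabla f|^2\rho$.

Take $f=\sqrt{\mu/\rho}$. Then $\int(f-1)^2\rho=2(1-\int f\rho)\le2\,\mathrm{Var}_\rho f\le CJ$. The displayed inequality for $f-1$ gives $\int(1+|y|^2)\psi^2\le CJ$. Since $\nabla\psi=\sqrt\rho\,\nabla f+\frac12\psi\nabla\log\rho$, the first claim follows.

Next, $H(\mu|\rho)\le\log\|\mu\|_2^2+C\int(1+|y|^2)\mu\le C(1+J)$. Together with the Poincar\'e inequality, this gives the second claim by Rothaus' lemma \cite[Proposition 5.1.3]{BGL}.

Finally, $\mu-\rho=2\sqrt\rho\,\psi+\psi^2$ and $W^{1,4/3}\subset H^{1/2}$. So
\[
\|\mu-\rho\|_{H^{1/2}}\le C\|\psi\|_{H^1}(1+\|\psi\|_4),
\]
and $\|\psi\|_4^2\le C\|\psi\|_2\|\psi\|_{H^1}\le CJ^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sde}]
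Starting from $(s,a)$ with $s>0$, equation \eqref{sde} is well posed, and $X-\sqrt2B$ obeys a uniform $C^{1/2}$ bound by \eqref{smooth}. Such solutions are thus tight for bounded $a$, and their limits are solutions. This gives existence for $s=0$.

Let $\rho_t,\rho'_t$ be the densities of two solutions starting from $(0,a)$. By Lemma \ref{lem:gauss} and scaling, $y(t)=H(\rho'_t|\rho_t)$ is bounded. By Lemma \ref{lem:func}, $ty'=-tI(\rho'_t|\rho_t)\le-cy$. Hence $y=0$ by \eqref{ode}. Since the equation is well posed at positive times, the law of the path is unique. Tightness and uniqueness give continuity in $(s,a,w_0)$.

For $\varphi\in C_c$, let $\varphi_s(a)=\E[\varphi(X(t))|X(s)=a]$. Then $\la w_t,\varphi\ra=\la w_s,\varphi_s\ra$ for $s>0$, and $\varphi_s\to\varphi_0$ in $C_0$ as $s\to0$. This proves the formula for $w_t$.
\end{proof}

We also need standard inequalities for random vectors in a separable Hilbert space. The arguments are those of \cite{Pi} and \cite{LLN}.

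\begin{lem}\label{lem:conc}
There is a universal $c>0$ such that the following hold.

(i) If $\xi_1,\dots,\xi_N$ are independent and centered with $\E e^{|\xi_i|^2}\le2$, then $\E e^{c|\sum\xi_i|^2/N}\le2$. If $M$ is a continuous martingale with $M_0=0$ and quadratic variation at most $1$, then $\E e^{c\sup|M|^2}\le2$.

(ii) If $z_1,\dots,z_N$ are independent and the $\phi_{ij}(z_i,z_j)$, $i\ne j$, are bounded by $1$ and centered in each variable separately, then $\E e^{c|\sum\phi_{ij}|/N}\le2$.
\end{lem}

\begin{proof}
The Hessian of $x\mapsto\cosh(\lambda|x|)$ is at most $\lambda^2\cosh(\lambda|x|)$. By Taylor's formula, $\E\cosh(\lambda|x+\xi_i|)\le e^{C\lambda^2}\cosh(\lambda|x|)$. By It\^o's formula, $\cosh(\lambda|M_t|)e^{-\lambda^2\la M\ra_t/2}$ is a supermartingale. Both statements of (i) follow by optimizing in $\lambda$.

For martingale differences $d_j$ and $q\ge2$, we have
\begin{equation}\label{rio}
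\Big\|\sum d_j\Big\|_{L^q}^2\le(q-1)\sum\|d_j\|_{L^q}^2 .
\end{equation}
This is \cite{Ri} in the real case. The Hilbert case follows by applying an independent isonormal Gaussian process to the $d_j$. Using \eqref{rio} in $j$, and then in $i$ given $z_j$, we get $\|\sum_{i<j}\phi_{ij}\|_{L^q}\le qN$. The same holds for $i>j$, and (ii) follows.
\end{proof}

\section{Uniform stability of the linearized equation}\label{sec:lin}

The adjoint of \eqref{NS} linearized around $w$ is the backward equation
\begin{equation}\label{adj}
\partial_s\varphi+\Delta\varphi+\cA_s\varphi=0,\qquad
\cA_s\varphi(x)=\int T\varphi(x,y)w_s(y)\,dy .
\end{equation}
Equivalently, $\cA_s\varphi=u_s\cdot\nabla\varphi-K*(w_s\nabla\varphi)$, with a scalar product in the convolution. By \eqref{smooth}, $\|\cA_s\varphi\|_{C^j_b}\le C_j\|\nabla\varphi\|_{C^j_b}$ for $s\in[1/2,1]$. Duhamel's formula then shows that \eqref{adj} is well posed among functions with bounded gradient. After scaling, it also gives
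\begin{equation}\label{local}
\|\nabla^{1+j}\varphi_s\|_\infty\le C_j(t-s)^{-j/2}\|\nabla\varphi_t\|_\infty,\qquad t/2\le s<t .
\end{equation}
Iterating \eqref{local} only yields a growth like $s^{-C}$ as $s\to0$. We need an exponent below $1/2$.

\begin{prop}\label{prop:lin}
Let $|w_0|(\R^2)\le A$, and let $\varphi$ solve \eqref{adj} on $(0,1]$, with $\varphi_1$ a Schwartz function such that $\|\varphi_1\|_{C^1_b}\le1$. Then
\[
\|\nabla\varphi_s\|_\infty\le Cs^{-1/4},\qquad\|\nabla^2\varphi_s\|_\infty\le Cs^{-3/4}(1-s)^{-1/2}.
\]
As $s\to0$, $\varphi_s$ converges uniformly to some $\varphi_0$ with $\|\varphi_0\|_\infty\le C$.
\end{prop}

\begin{proof}
It suffices to prove the first bound. The second then follows from \eqref{local} with $t=\min(1,2s)$. The last assertion follows from Duhamel's formula, since $\|\cA_s\varphi_s\|_\infty\le Cs^{-3/4}$.

\step1 Suppose that $w_s=\alpha\Gamma_s$ with $\alpha\in\R$, and that $\varphi$ solves \eqref{adj} on $[1,\infty)$ with $\|\nabla\varphi_s\|_\infty\to0$ as $s\to\infty$. We show that $\nabla\varphi=0$.

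We claim that $\int f\,(\cA_sf)\,\Gamma_s=0$ for any smooth $f$ with bounded gradient. The transport part vanishes because $\dv(u_s\Gamma_s)=0$. For the other part, put $g=f\Gamma_s$ and write $\Gamma_s\nabla f=\nabla g+yg/2s$. We have $K*\nabla g=0$. Moreover $K(x-y)\cdot y=K(x-y)\cdot x$ is antisymmetric in $(x,y)$, so its integral against $g\otimes g$ vanishes. This proves the claim.

Let $V(s)$ be the variance of $\varphi_s$ under $\Gamma_s$. Apply the claim to $\varphi_s$ minus its mean. With the Gaussian Poincar\'e inequality, we get
\[
V'(s)=2\int|\nabla\varphi_s|^2\Gamma_s\ge V(s)/s .
\]
So $V(s)/s$ is nondecreasing. It is also at most $2\|\nabla\varphi_s\|_\infty^2$, which tends to $0$. Hence $V=0$.

\step2 Suppose that the first bound fails. Then there are pairs $(w^n,\varphi^n)$ and times $\sigma_n>0$ such that the maximum of $s^{1/4}\|\nabla\varphi^n_s\|_\infty$ over $[\sigma_n,1]$ tends to infinity. Let it be attained at $s_n$. By \eqref{local}, $s_n\to0$. Rescale so that $s_n$ becomes $1$, translate in space, and multiply $\varphi^n$ by a constant. We obtain new pairs such that
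\[
\|\nabla\varphi^n_s\|_\infty\le s^{-1/4}\ \text{ on }[1,1/s_n],\qquad|\nabla\varphi^n_1(0)|\ge1/2 .
\]
By \eqref{smooth} and \eqref{local}, a subsequence of $(w^n,\varphi^n-\varphi^n_1(0))$ converges locally uniformly with all derivatives. The nonlocal terms converge too, because the region $|x-y|>r$ contributes at most $C/r$. The limit $w$ is a solution as in Theorem \ref{th:NS}. The limit $\varphi$ solves \eqref{adj} on $[1,\infty)$, with $\|\nabla\varphi_s\|_\infty\le s^{-1/4}$ and $\nabla\varphi_1\ne0$.

\step3 For this limit, $s^{1/8}\|\nabla\varphi_s\|_\infty$ tends to $0$ at infinity, and it is positive by \eqref{local}. Let $t_n$ be a point where it attains its maximum over $[n,\infty)$. Repeat Step 2, rescaling now at time $t_n$. We obtain a pair $(\tilde w,\tilde\varphi)$ with $\|\nabla\tilde\varphi_s\|_\infty\le s^{-1/8}$ on $[1,\infty)$ and $\nabla\tilde\varphi_1\ne0$. Since $t_n\to\infty$, Theorem \ref{th:NS}(iii) shows that $\tilde w$ is a translate of $\alpha\Gamma_s$, or is zero if the centers escape to infinity. This contradicts Step 1.
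\end{proof}

\section{A priori estimates for the particle system}\label{sec:apriori}

In Sections \ref{sec:apriori} to \ref{sec:marg} we are in the setting of Theorem \ref{th:global}, and we put $\eta_t=W_t-w_t$.

We first regularize the kernel in a scale invariant way. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. The field $K^\delta(x)=\chi(|x|/\delta)K(x)$ is smooth, odd and divergence free. In \eqref{ps} we replace $K$ by $K^{\e\sqrt s}$, where $\e\le1/N$ is smaller than the constants $\delta$ chosen below. We do not modify $w$ or $R_t$. All our estimates are uniform in $\e$, and we let $\e\to0$ in Section \ref{sec:concl}.

Given the labels, the drift $b_i=(K^{\e\sqrt t}*W_t)(x_i)$ is divergence free on $\R^{2N}$. The conditional density of the positions, still denoted by $F_t$, solves $\partial_tF+b\cdot\nabla F=\Delta F$. Lemma \ref{lem:gauss} applies to $F_t$, with constants depending on $N$ and $\e$ but not on the labels. This justifies the differentiations and integrations by parts below. It also shows that each scale invariant quantity to which we apply \eqref{ode} is bounded in time. These constants play no other role.

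The first estimate follows the method of Nash and Aronson, with attention to the dependence on the dimension; compare \cite{CL}. Put $\kappa=1/(8+8A^2)$ and $a=(a_1,\dots,a_N)$.

\begin{lem}\label{lem:nash}
Given the labels, we have
\[
\int F_t^2\,dx\le2t^{-N},\qquad\int F_t^2e^{2\kappa|x-a|^2/t}\,dx\le C^Nt^{-N}.
\]
In particular, $F_1(B)\le C^N\gamma(B)^{1/2}$ for every Borel set $B\subset\R^{2N}$, where $\gamma$ is the Gaussian law proportional to $e^{-2\kappa|x-a|^2}$.
\end{lem}

\begin{proof}
The ball of radius $\sqrt{N/t}$ in $\R^{2N}$ has volume at most $(\pi e/t)^N$. Splitting Fourier space along it gives $\|F\|_2^2\le t^{-N}+(t/N)\|\nabla F\|_2^2$. Since $\frac d{dt}\|F\|_2^2=-2\|\nabla F\|_2^2$, the function $y=t^N\|F\|_2^2$ satisfies $ty'\le-Ny+2N$. The first bound follows from \eqref{ode}.

Let $\phi=\kappa|x-a|^2/t$ and $f=Fe^\phi$. Then
\[
\frac12\frac d{dt}\|f\|_2^2=-\|\nabla f\|_2^2+\int\big(\partial_t\phi+|\nabla\phi|^2+b\cdot\nabla\phi\big)f^2 .
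\]
In the plane, $\dv(x/|x|)=1/|x|$, so $\int f^2/|x|\le2\int|f||\nabla f|$. Using this in the variable $x_j$, on which $\nabla_i\phi$ does not depend, we get
\[
\Big|\int b\cdot\nabla\phi\,f^2\Big|\le\frac{2A}N\sum_{i\ne j}\|f\nabla_i\phi\|_2\|\nabla_jf\|_2\le\|\nabla f\|_2^2+A^2\|f\nabla\phi\|_2^2 .
\]
By the choice of $\kappa$, it follows that
\[
t\frac d{dt}\|f\|_2^2\le-\int\phi f^2\le-2N\big(\|f\|_2^2-e^{4N}\|F\|_2^2\big).
\]
We conclude by \eqref{ode} for $t^N\|f\|_2^2$. The last assertion is the Cauchy-Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:ld}
For every $\theta>0$, we have $\Prob(\|\eta_1\|_\HH>\theta)\le C_\theta e^{-c_\theta N}$.
\end{prop}

\begin{proof}
\step1 Let $e_n(x)=\|\Gamma_{1/n}*N^{-1}\sum_i\delta_{x_i}\|_2^2$. We show that for $f\in H^1(\R^{2N})$,
\begin{equation}\label{form}
cN\int e_nf^2\le\|\nabla f\|_2^2+C_n\|f\|_2^2 .
\end{equation}
Assume that $\|f\|_2=1$. Under the law $f^2$, let $\mu_j$ be the conditional density of $x_j$ given the other variables. We have $e_n=N^{-2}\sum_{i,j}\Gamma_{2/n}(x_i-x_j)$, and the $L^2$ norm of $\Gamma_{2/n}*N^{-1}\sum_{i\ne j}\delta_{x_i}$ is at most $e_n^{1/2}$. Hence
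\[
\E e_n\le\frac{C_n}N+\frac1N\sum_j\big(\E\|\mu_j\|_2^2\big)^{1/2}(\E e_n)^{1/2}.
\]
By Ladyzhenskaya's inequality, $\|\mu_j\|_2^2\le C\|\nabla\sqrt{\mu_j}\|_2^2$. So $\sum_j\E\|\mu_j\|_2^2\le C\|\nabla f\|_2^2$, and \eqref{form} follows.

\step2 We show that for each $j\ge1$ there is $L_j$, independent of $n$, such that
\begin{equation}\label{fk}
\Prob\Big(\int_{1/j}^1e_n(X(s))\,ds>L_j\Big)\le C_ne^{-N}.
\end{equation}
Condition on the labels. For $t\ge1/j$, let $v_t$ be the density of the law of $X(t)$ weighted by $\exp(cN\int_{1/j}^te_n(X(s))ds)$. It solves $\partial_tv+b\cdot\nabla v=\Delta v+cNe_nv$. By \eqref{form} and Lemma \ref{lem:nash}, $\|v_1\|_2\le C_nj^{N/2}$. By Lemma \ref{lem:nash} again, there is a ball $B=\{|x-a|^2\le CN\}$ with $F_1(B^c)\le e^{-N}$, and its volume is at most $C^N$. The probability in \eqref{fk} is therefore at most $e^{-N}+e^{-cNL_j}\|v_1\|_2|B|^{1/2}$. It remains to take $L_j$ large.

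\step3 Let $T^\e_s$ be defined like $T$, with the kernel $K^{\e\sqrt s}$. It\^o's formula gives
\begin{equation}\label{ito}
d\la W_s,\varphi\ra=\Big(\la W_s,\Delta\varphi\ra+\frac12\la W_s\otimes W_s,T^\e_s\varphi\ra\Big)ds+d\la\cM_s,\varphi\ra .
\end{equation}
Here $\cM$ is an $\HH$-valued martingale whose quadratic variation on $[0,1]$ is at most $C/N$. Let $\Omega_n$ be the event on which
\[
\|\eta_0\|_\HH+\sup_{s\le1}\|\cM_s\|_\HH\le\frac1n,\qquad\int_{1/j}^1e_n(X(s))\,ds\le L_j\ \text{ for all }j\le n .
\]
By Lemma \ref{lem:conc}(i) and \eqref{fk}, $\Prob(\Omega_n^c)\le C_ne^{-c_nN}$. It thus suffices to find $n$, depending only on $\theta$ and $A$, such that $\|\eta_1\|_\HH\le\theta$ on $\Omega_n$ whenever $N\ge n$.

\step4 Suppose that there is no such $n$. For each $n$, choose a system with $N\ge n$ and a realization $W^n$ in $\Omega_n$ with $\|\eta^n_1\|_\HH>\theta$. We have $\|\eta\|_\HH^2=\la\eta,\phi*\eta\ra$ for a fixed even $\phi\in C_0$, and $|\eta^n_1|(\R^2)\le2A$. The conditions defining $\Omega_n$ are translation invariant, so we may assume that
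\begin{equation}\label{contra}
|\la\eta^n_1,\phi\ra|\ge\theta^2/2A .
\end{equation}
By \eqref{ito} and Ascoli's theorem, along a subsequence $W^n_s\to\bar w_s$ vaguely for every $s\in[0,1]$, and $\bar w$ is vaguely continuous on $[0,1]$. Also $w^n_0\to\bar w_0$, so $w^n_1\to w_1$, where $w$ is the solution starting from $\bar w_0$.

For $r^2\ge1/n$, the measure $|W^n_s|\otimes|W^n_s|$ gives mass at most $Cr^2e_n$ to $\{|x-y|\le r\}$. For $\varphi\in C_c^\infty$, the function $T\varphi$ is bounded, continuous off the diagonal, and vanishes at infinity. We can therefore pass to the limit in \eqref{ito}, and $\bar w$ satisfies \eqref{weak} on $(0,1]$. By Fatou's lemma, $\bar w\in L^2((1/j,1)\times\R^2)$ for all $j$. Since its mass is bounded, $\bar w\in L^4((1/j,1),L^{4/3})$.

We have $\|(K*f)g\|_1\le C\|f\|_{4/3}\|g\|_{4/3}$ and $\|\nabla\Gamma_t\|_{4/3}=Ct^{-3/4}$. So $\bar w$ satisfies the Duhamel formulation of \eqref{NS} at positive times. By the Hardy-Littlewood-Sobolev inequality in time, the bilinear term of this formulation is bounded on $L^4_tL^{4/3}_x$. Working on short intervals, we get uniqueness in this space. For a.e.\ $s$ we have $\bar w_s\in L^1\cap L^2$, and the solution of Theorem \ref{th:NS} starting from $\bar w_s$ is bounded in $L^{4/3}$. It thus coincides with $\bar w$ after time $s$. Hence $\bar w\in C((0,1],L^1\cap L^\infty)$, and $\bar w=w$ by Theorem \ref{th:NS}(i). This contradicts \eqref{contra}.
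\end{proof}

\section{Main estimate for the whole system}\label{sec:renyi}

We work at time $1$. Write $\rho_i=\rho_1^{a_i}$ and $\sigma_i=\nabla\log\rho_i(x_i)$, so that $|\sigma_i|\le C(1+|x_i-a_i|)$. Set
\[
\zeta=\frac1N\sum_jm_j\rho_j-w,\qquad\Theta=(\eta,\zeta)\in\HH\times H^{1/2}.
\]
We denote the norm of this product space by $|\cdot|$. The variable $\Theta$ is bounded by $C$. By Proposition \ref{prop:sde} and Lemma \ref{lem:conc}(i), $\zeta$ is centered and $\E\exp(cN\|\zeta\|_{H^{1/2}}^2)\le2$.

For $\delta\in(\e,1)$, let $K^<=K^\e-K^\delta$. Then
\[
|K^<(x)|\le|x|^{-1}\ind_{|x|\le\delta},\qquad\|K^<\|_{H^{-1/2}}\le C\|K^<\|_{4/3}\le C\delta^{1/2}.
\]
Define $v=K^\delta*\eta+K^<*\zeta$ and $\beta_{ij}=m_j\,K^<*(\delta_{x_j}-\rho_j)(x_i)$. Then
\begin{equation}\label{split}
b_i-u(x_i)=v(x_i)+\frac1N\sum_{j\ne i}\beta_{ij}+O\Big(\frac1N\Big),\qquad\|v\|_\infty\le C_\delta|\Theta| .
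\end{equation}
The remainder is $((K^\e-K)*w-N^{-1}m_iK^<*\rho_i)(x_i)$. The bound on $v$ holds because $K^\delta$ has a smooth compactly supported curl, so that its Fourier transform is $O(|\xi|^{-1})$ and decays rapidly. Note that $v$ is linear in $\Theta$ and that $\beta_{ij}$ is divergence free in $x_i$. We put
\[
S=\frac1N\sum_{i\ne j}\sigma_i\cdot\beta_{ij}.
\]

For $p\in(1,1+\kappa]$, let
\[
h=\frac{dF}{dR},\qquad Z=\E_Rh^p,\qquad D=\frac{\log Z}{p-1},\qquad Q=\frac{h^p}Z\,R .
\]
For $p=1$, let $Q=F$ and $D=H(F|R)$. The constants in the next two lemmas do not depend on $p\in[1,1+\kappa]$.

\begin{lem}\label{lem:sing}
We have
\begin{equation}\label{lsi}
D\le H(Q|R)\le CI(Q|R),\qquad H(Q|F)\le(p-1)H(Q|R),
\end{equation}
and $|\E_QS|\le C\delta^{1/2}(1+I(Q|R))$.
\end{lem}

\begin{proof}
\step1 A direct computation gives $H(Q|F)=(1-1/p)(H(Q|R)-D)$. Since $D\ge0$, this proves the first and last inequalities of \eqref{lsi}. The labels have the same law under $F$ and $R$, so the relative entropy of their law under $Q$ is at most $H(Q|F)$. Given the labels, $R$ is a product measure and the logarithmic Sobolev inequality of Lemma \ref{lem:func} tensorizes. Thus $H(Q|R)\le H(Q|F)+CI(Q|R)$. As $H(Q|F)\le\frac12H(Q|R)$, we get \eqref{lsi}.

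\step2 Given the labels, $R\ge C^{-N}e^{-|x-a|^2/2}$. With $f=Fe^{\kappa|x-a|^2}$, and since $p\le1+\kappa$, we obtain
\[
F^pR^{1-p}\le C^N(1+f^2)e^{-\kappa|x-a|^2/2}.
\]
Let $d=|x-a|^2/N$. Lemma \ref{lem:nash} and $Z\ge1$ give $\E_Qe^{\kappa Nd/4}\le C^N$. Hence, for a constant $L$ large enough,
\begin{equation}\label{tail}
\E_Q\big[(1+d)^2\ind_{d>L}\big]\le Ce^{-N}.
\end{equation}

\step3 Let $Y_j=\sum_{i\ne j}\sigma_i\cdot K^<(x_i-\cdot)$ and $y_j=\|Y_j\|_{H^{-1/2}}/(N\delta^{1/2})$. Under $R$ the terms of $Y_j$ are independent, with Gaussian tails. They are centered because $\int\nabla\rho_i(x)\cdot K^<(x-y)dx=0$. Lemma \ref{lem:conc}(i) and the entropy inequality give
\[
N\E_Qy_j^2\le C(1+H(Q|R)).
\]
Also $y_j^2\le C(1+d)$, so $y_j^4\le C(1+L)y_j^2+C(1+d)^2\ind_{d>L}$. By \eqref{tail}, $N\E_Qy_j^4$ obeys the same bound.

Under $Q$, let $\mu_j$ be the conditional density of $x_j$ given all the labels and the other positions. Let $J_j=I(\mu_j|\rho_j)$, so that $\sum_j\E_QJ_j=I(Q|R)$. Since $Y_j$ does not depend on $x_j$, we have $\E_QS=N^{-1}\sum_j\E_Q[m_j\la\mu_j-\rho_j,Y_j\ra]$. By Lemma \ref{lem:func},
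\[
|\E_QS|\le C\delta^{1/2}\sum_j\E_Q\big[(J_j^{1/2}+J_j^{3/4})y_j\big]\le C\delta^{1/2}\sum_j\E_Q\big[J_j+y_j^2+y_j^4\big].
\]
We conclude by \eqref{lsi}.
\end{proof}

\begin{lem}\label{lem:diff}
For all $t>0$, we have $tD_t'\le-\frac t4I(Q_t|R_t)+C\big(1+N\E_{Q_t}|\Theta_t|^2\big)$.
\end{lem}

\begin{proof}
By scaling, take $t=1$. The equations for $F$ and $R$ give
\[
D'=-\frac1pI(Q|R)+\sum_i\E_Q\Big[(b_i-u(x_i))\cdot\nabla_i\log\frac{dQ}{dR}\Big].
\]
Insert \eqref{split}. By Young's inequality, $v$ and the remainder contribute at most $\frac18I(Q|R)+C_\delta(1+N\E_Q|\Theta|^2)$. Since $\beta_{ij}$ is divergence free in $x_i$, we have $\int\beta_{ij}\cdot\nabla_iQ\,dx_i=0$. So the terms $\beta_{ij}$ contribute exactly $-\E_QS$. Choose $\delta$ so that the constant $C\delta^{1/2}$ of Lemma \ref{lem:sing} is at most $1/8$, and recall that $p\le2$.
\end{proof}

\begin{lem}\label{lem:duh}
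Let $\omega$ be the probability density on $(0,1)$ proportional to $s^{-3/4}(1-s)^{-1/2}$. In $\HH$ we have
\[
\eta_1=\Lambda+\int_0^1\omega(s)U_s\,ds .
\]
Here $\Lambda$ is centered with $\E e^{cN\|\Lambda\|_\HH^2}\le2$, and $U_s$ is a function of $(\ell_i,X_i(s))_{i\le N}$ with $\E_{R_s}e^{cN\|U_s\|_\HH}\le2$.
\end{lem}

\begin{proof}
Let $\varphi_1$ be a Schwartz function in the unit ball of the dual of $\HH$, and let $\varphi_s$ solve \eqref{adj}. Subtract \eqref{weak} from \eqref{ito}, with the time dependent test function $\varphi_s$. The terms linear in $\eta$ cancel by \eqref{adj}. Proposition \ref{prop:lin} allows us to integrate down to $s=0$, and we find
\begin{align*}
\la\eta_1,\varphi_1\ra={}&\la\eta_0,\varphi_0\ra+\frac{\sqrt2}N\sum_im_i\int_0^1\nabla\varphi_s(X_i(s))\cdot dB_i(s)\\
&+\int_0^1\Big[\frac12\la\eta_s\otimes\eta_s,T^\e_s\varphi_s\ra+\big\la(\eta_s+\tfrac12w_s)\otimes w_s,(T^\e_s-T)\varphi_s\big\ra\Big]ds .
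\end{align*}
Each term is linear in $\varphi_1$. By Proposition \ref{prop:lin}, the maps sending $\varphi_1$ to $\varphi_0(x)$, $\nabla\varphi_s(x)$ and $T^\e_s\varphi_s(x,y)$ are elements of $\HH$, with norms at most $C$, $Cs^{-1/4}$ and $C\omega(s)$.

The first line defines $\Lambda$. It is an average of bounded independent centered vectors, plus a martingale with quadratic variation at most $C/N$. So Lemma \ref{lem:conc}(i) applies.

The last bracket defines $\omega(s)U_s$. Its second term is $O(\e^2\omega(s))$, since $\|w_s\|_\infty\le C/s$. For its first term, write $\eta_s=N^{-1}\sum_i\xi_i$, where $\xi_i=m_i\delta_{x_i}-\E_{R_s}[m_i\delta_{x_i}]$. The products $\xi_i\otimes\xi_i$ contribute $O(\omega(s)/N)$. Lemma \ref{lem:conc}(ii) applies under $R_s$ to the products $\xi_i\otimes\xi_j$ with $i\ne j$.
\end{proof}

\begin{prop}\label{prop:renyi}
There is $p>1$, depending only on $A$, such that for all $t>0$,
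\[
Z_t\le C,\qquad\E e^{cN|\Theta_t|^2}\le C,\qquad|\E\Theta_t|\le C/N .
\]
Moreover, $H_N=H(F_t|R_t)$ and $I_N=I(F_t|R_t)$ satisfy
\begin{equation}\label{HN}
H_N\le C,\qquad tH_N'\le-\frac t4I_N+C .
\end{equation}
\end{prop}

\begin{proof}
\step1 Let $C_0$ be the constant of Lemma \ref{lem:diff}. By \eqref{lsi} and scaling, $H(Q_t|R_t)\le C_1tI(Q_t|R_t)$. Put $L=8C_0C_1$, $\lambda=L(p-1)$, and
\[
Z_*=\sup_tZ_t,\qquad E_*=\sup_t\E e^{\lambda N|\Theta_t|^2}.
\]
Both are finite. By the entropy inequality and \eqref{lsi},
\[
N\E_{Q_t}|\Theta_t|^2\le\frac{H(Q_t|F_t)+\log E_*}\lambda\le\frac{H(Q_t|R_t)}L+\frac{\log E_*}\lambda .
\]
Lemma \ref{lem:diff} then gives $tD'\le-D/8C_1+C_0(1+\lambda^{-1}\log E_*)$. By \eqref{ode}, we get $D\le L(1+\lambda^{-1}\log E_*)$, that is,
\begin{equation}\label{loop}
Z_*\le e^\lambda E_* .
\end{equation}

\step2 Let $c$ be the constant of Lemma \ref{lem:duh}, and fix $\theta=c/8L$. Let $\bar U=\int_0^1\omega(s)\|U_s\|_\HH ds$. On the event $\|\eta_1\|_\HH\le\theta$, we have $\|\eta_1\|_\HH^2\le\|\Lambda\|_\HH^2+2\theta\bar U$. On its complement we use Proposition \ref{prop:ld} and $|\Theta|\le C$. Thus
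\[
\E e^{\lambda N|\Theta_1|^2}\le\Big(\E e^{2\lambda N(\|\Lambda\|_\HH^2+\|\zeta\|_{H^{1/2}}^2)}\Big)^{1/2}\Big(\E e^{4\lambda\theta N\bar U}\Big)^{1/2}+C_\theta e^{(C\lambda-c_\theta)N}.
\]
Now fix $p$ so close to $1$ that $C\lambda\le c_\theta$ and that the first expectation on the right is at most $2$. The conjugate exponent $p'$ satisfies $4\lambda\theta p'=4L\theta p\le c$. By the Jensen and H\"older inequalities,
\[
\E e^{4\lambda\theta N\bar U}\le\sup_sZ_s^{1/p}\big(\E_{R_s}e^{cN\|U_s\|_\HH}\big)^{1/p'}\le2Z_* .
\]
Scaling does not change $Z_*$, so the same bounds hold at all times. Hence $E_*\le2Z_*^{1/2}+C_\theta$. With \eqref{loop}, this bounds $Z_*$ and $E_*$.

\step3 By H\"older's inequality we now have $\E\|U_s\|_\HH\le C/N$. Since $\Lambda$ and $\zeta$ are centered, $|\E\Theta|\le C/N$. Finally, $H_N\le D\le C$ by Jensen's inequality, and Lemma \ref{lem:diff} with $p=1$ gives the rest of \eqref{HN}.
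\end{proof}

\section{The hierarchy of marginals}\label{sec:marg}

We now assume that the labels are i.i.d. Let $z_i=(\ell_i,x_i)$, and let $\E_k$ denote conditional expectation under $F$ given $z_1,\dots,z_k$. Let $F_k$ and $R_k$ be the laws of these variables under $F$ and $R$. Put
\[
h_k=\frac{dF_k}{dR_k},\qquad H_k=H(F_k|R_k),\qquad I_k=I(F_k|R_k).
\]
By convexity $H_k\le H_N$ and $I_k\le I_N$. By Lemma \ref{lem:func}, $H_k\le CtI_k$ at time $t$. The next two lemmas are stated at time $1$.

The first lemma says that $k$ vortices carry only a fraction $k/N$ of the variance of $\Theta$.

\begin{lem}\label{lem:decor}
We have $\E|\E_k\Theta|^2\le Ck/N^2$.
\end{lem}

\begin{proof}
Let $\Theta'=\Theta-\E\Theta$. By Proposition \ref{prop:renyi}, $|\E\Theta|\le C/N$ and $\|\Theta'\|_{L^4}^2\le C/N$. Choose $n=\lfloor N/k\rfloor$ disjoint blocks $Y_1,\dots,Y_n$, each made of $k$ variables $z_i$. By symmetry, $\E[\Theta'|Y_j]=f(Y_j)$ for one function $f$. It suffices to show that $n\E|f(Y_1)|^2\le C\|\Theta'\|_{L^4}^2$. We use that, by H\"older's inequality and $Z\le C$, the $L^q(F)$ norm is at most $C$ times the $L^{qp'}(R)$ norm.

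Let $B=\{h_k<1/2\}$. By superadditivity, $nH_k\le H_N\le C$. Since $H_k=\E_R[h_k\log h_k-h_k+1]$, we get $R_k(B)\le C/n$. Under $R$, the number $n_B$ of blocks lying in $B$ is thus binomial with bounded mean. Hence $\|n_B\|_{L^2(F)}\le C$, and
\[
n\E\big[|f|^2\ind_B(Y_1)\big]\le\E\big[|\Theta'|^2n_B\big]\le C\|\Theta'\|_{L^4}^2 .
\]

Let $\tilde f=f\ind_{B^c}$ and $e=\E|\tilde f(Y_1)|^2$, so that $\E_R|\tilde f(Y_1)|^2\le2e$. Let $(Y'_j)$ be the blocks of an independent sample of $R$, and set
\[
d_j=\tilde f(Y_j)-\tilde f(Y_j'),\qquad V^2=\sum_j|d_j|^2,\qquad\Xi=\Big|\sum_jd_j\Big|\Big/V,
\]
with $0/0=0$. Under $R\otimes R$, the $d_j$ are independent and symmetric. Applying \eqref{rio} to their random signs shows that all the moments of $\Xi$ are bounded. Hence $\|\Xi\|_{L^4}\le C$ under $F\otimes R$. Under this last law $\E V^2\le6ne$ and, as $\Theta'$ is centered,
\[
ne=\E\Big\la\Theta',\sum_jd_j\Big\ra\le\|\Theta'\|_{L^4}\|\Xi\|_{L^4}\|V\|_{L^2}\le C\|\Theta'\|_{L^4}(ne)^{1/2}.\qedhere
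\]
\end{proof}

The second lemma is the one that removes the restriction on the viscosity.

\begin{lem}\label{lem:outer}
For every $\theta\in(0,1)$ there is $\delta>0$ such that, for $N\ge24/\theta$ and $k\le N/2$,
\[
\E|\E_k\beta_{1,k+1}|^2\le C\theta\,\frac{I_{k+1}}{k+1}+C_\theta2^{-N}.
\]
\end{lem}

\begin{proof}
Let $B_r$ be the disc of radius $r$ centered at $x_1$, and let $\pi(r)=\E_k\ind_{x_{k+1}\in B_r}$.

\step1 By exchangeability, $\pi(r)$ is the conditional mean of the fraction of the indices $j>k$ with $x_j\in B_r$. If $\pi(r)>\theta$, this fraction exceeds $\theta/2$ with conditional probability at least $\theta/2$. In that case at least $\theta N/4$ of the points $x_j$, $j>k$, lie in $B_r$. For $r\le1$, this event has probability at most $2^Nr^{\theta N/2}$ under the Gaussian law $\gamma$ of Lemma \ref{lem:nash}. So $\Prob(\pi(r)>\theta)\le2\theta^{-1}C^Nr^{\theta N/4}$. Since $\theta N/8\ge3$, there is $r_0\le\sqrt\theta$, depending only on $\theta$ and $A$, such that
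\[
\Prob(\pi(r)>\theta)\le2\theta^{-1}2^{-N}r^3\qquad\text{for }r\le r_0 .
\]
Let $r_*$ be the largest $r\in\{2^{-j}r_0:j\ge0\}$ with $\pi(r)\le\theta$. If $r_*<r_0$, then $\pi(2r_*)>\theta$. Summing over $j$, we obtain
\begin{equation}\label{radius}
\E\big[r_*^{-2}\ind_{r_*<r_0}\big]\le C_\theta2^{-N}.
\end{equation}

\step2 Take $\delta=\sqrt\theta\,r_0\le\theta$. Let $\mu$ be the conditional density of $x_{k+1}$ given $z_1,\dots,z_k$ and $\ell_{k+1}$. Put $\rho=\rho_{k+1}$, $\psi=\sqrt\mu-\sqrt\rho$ and $J=I(\mu|\rho)$, so that $\E J=I_{k+1}/(k+1)$. Taking $x_1$ as the origin, we have
\[
|\E_k\beta_{1,k+1}|\le A\,\E_k\int_{B_\delta}\frac{2\sqrt\rho\,|\psi|+\psi^2}{|x|}\,dx .
\]
By Lemma \ref{lem:func}, the first part of the integral is at most $C\delta^{1/2}\|\psi\|_4\le C\sqrt{\theta J}$.

For the second part, let $\delta'=\sqrt\theta\,r_*$. The field $\min(1,\delta'/|x|)\,x/|x|$ has divergence $|x|^{-1}\ind_{B_{\delta'}}$. It is bounded by $1$, and by $\sqrt\theta$ outside $B_{r_*}$. Integrating by parts and using $\|\psi\|_2^2\le2$, we get
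\[
\int_{B_\delta}\frac{\psi^2}{|x|}\le2\|\nabla\psi\|_2\Big(\|\psi\|_{L^2(B_{r_*})}+\sqrt{2\theta}\Big)+\frac2{\delta'}\ind_{r_*<r_0}.
\]
The last term accounts for $B_\delta\setminus B_{\delta'}$. As $\psi^2\le\mu+\rho$, we have
\[
\E_k\|\psi\|_{L^2(B_{r_*})}^2\le\pi(r_*)+Cr_0^2\le C\theta .
\]
By the Cauchy-Schwarz inequality and Lemma \ref{lem:func},
\[
|\E_k\beta_{1,k+1}|^2\le C\theta\,\E_kJ+C\theta^{-1}r_*^{-2}\ind_{r_*<r_0}.
\]
We conclude by \eqref{radius}.
\end{proof}

\begin{prop}\label{prop:marg}
For all $t>0$ and $k\le N$, we have $H_k\le Ck^2/N^2$.
\end{prop}

\begin{proof}
Fix $\theta$ so that the constant $C\theta$ of Lemma \ref{lem:outer} is at most $1/8$, and take the corresponding $\delta$. If $N<24/\theta$ or $k>N/4$, the result follows from $H_k\le H_N\le C$. We assume from now on that $N\ge24/\theta$.

\step1 The marginal $F_k$ solves the Fokker-Planck equation with drifts $\E_kb_i$. By symmetry,
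\[
H_k'=-I_k+k\,\E\big[(b_1-u(x_1))\cdot\nabla_1\log h_k\big],\qquad I_k=k\,\E|\nabla_1\log h_k|^2 .
\]
Let $t=1$ and $k\le N/2$, and insert \eqref{split}.

Since $v$ is linear in $\Theta$, we have $|\E_kv(x_1)|\le C|\E_k\Theta|$. By Lemma \ref{lem:decor}, $v$ and the remainder contribute at most $\frac14I_k+Ck^2/N^2$.

By symmetry and Lemma \ref{lem:outer}, the terms $\beta_{1j}$ with $j>k$ contribute at most
\[
\tfrac14I_k+k\,\E|\E_k\beta_{1,k+1}|^2\le\tfrac14I_k+\tfrac18I_{k+1}+Ck2^{-N}.
\]

Since $\beta_{1j}$ is divergence free in $x_1$, the terms with $2\le j\le k$ contribute
\[
-\frac{k(k-1)}N\,\E[\sigma_1\cdot\beta_{12}]=-\frac{k(k-1)}{N(N-1)}\,\E S .
\]
By Lemma \ref{lem:sing} with $p=1$, this is at most $Ck^2N^{-2}(1+I_N)$. After scaling, we have shown that
\begin{equation}\label{hier}
tH_k'\le-\frac t2I_k+\frac t8I_{k+1}+C\frac{k^2}{N^2}(1+tI_N),\qquad k\le N/2 .
\end{equation}

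\step2 Let $k\le N/4$ and $n=\lfloor N/2\rfloor$, and set $y=\sum_{j=k}^n2^{k-j}H_j$. We sum \eqref{hier} with these weights. Using $I_{n+1}\le I_N$ and $2^{k-n}\le C/N^2$, we get
\[
ty'\le-\frac t4\sum_{j=k}^n2^{k-j}I_j+C\frac{k^2}{N^2}(1+tI_N).
\]
Let $\tilde y=y+C'k^2N^{-2}H_N$. For $C'$ large, \eqref{HN} and the inequalities $H_j\le CtI_j$ give $t\tilde y'\le-c\tilde y+Ck^2/N^2$. By \eqref{ode}, $H_k\le\tilde y\le Ck^2/N^2$.
\end{proof}

\section{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Theorems \ref{th:global} and \ref{th:main}]
Fix $N$ and $t$. The vortices of \eqref{ps} do not meet. So, almost surely, they coincide on $[0,t]$ with the regularized ones for all small $\e$. The laws therefore converge in total variation as $\e\to0$. By Fatou's lemma and lower semicontinuity, the bounds of Propositions \ref{prop:renyi} and \ref{prop:marg} pass to the limit. The first gives Theorem \ref{th:global}. The second gives Theorem \ref{th:main}, since forgetting the initial positions decreases the relative entropy.
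\end{proof}

\begin{proof}[Proof of Theorem \ref{th:paths}]
\step1 We condition on the initial data. Let $u^N$ be the velocity of the solution of \eqref{NS} starting from $W_0$. We apply Section \ref{sec:renyi} with these deterministic labels. At time $1$, with $\mu_j$ and $J_j$ as in the proof of Lemma \ref{lem:sing} for $p=1$,
\[
\E|\beta_{ij}|\le A\|K^<\|_{4/3}\,\E\|\mu_j+\rho_j\|_4\le C\delta^{1/2}(1+\E J_j),
\]
by Lemma \ref{lem:func}. By \eqref{split}, Proposition \ref{prop:renyi} and scaling, at time $t$ we have
\[
\frac1N\sum_i\E|b_i-u^N_t(X_i(t))|\le t^{-1/2}\big(C_\delta N^{-1/2}+C\delta^{1/2}(1+tI_N)\big).
\]
By \eqref{HN}, $\int_t^{2t}I_N\,ds\le C$. So the integral of the right side over $(0,t_1)$ is at most $(C_\delta N^{-1/2}+C\delta^{1/2})\sqrt{t_1}$, whatever the initial data. By Fatou's lemma this bound holds for \eqref{ps}. Since $\delta$ is arbitrary, for every $t_1>0$,
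\begin{equation}\label{drift}
\frac1N\sum_i\E\int_0^{t_1}|b_i-u^N_t(X_i(t))|\,dt\longrightarrow0\qquad\text{as }N\to\infty .
\end{equation}

\step2 Let $\mathcal Q^N=N^{-1}\sum_i\delta_{(m_i,X_i)}$. By \eqref{drift} and $|u_t^N|\le Ct^{-1/2}$, the measures $\E\mathcal Q^N$ are tight, and so are the laws of $\mathcal Q^N$. As $W_0\to w_0$ in probability, $u^N\to u$ locally uniformly on $(0,\infty)\times\R^2$ in probability. So \eqref{drift} also holds with $u$ in place of $u^N$.

We finish with the usual martingale argument, as in \cite{FHM}. Let $\varphi\in C_c^\infty$, let $s<t$, and let $\Psi$ be a bounded continuous function of $m$ and of the path $\xi$ up to time $s$. The functional
\[
\mathcal F(g)=\int\Psi\,\Big[\varphi(\xi_t)-\varphi(\xi_s)-\int_s^t(\Delta\varphi+u_r\cdot\nabla\varphi)(\xi_r)\,dr\Big]g(dm,d\xi)
\]
is bounded and continuous. By It\^o's formula, $\mathcal F(\mathcal Q^N)$ is an average of $N$ orthogonal stochastic integrals, plus a term controlled by \eqref{drift}. Hence $\E|\mathcal F(\mathcal Q^N)|\to0$. Every limit point of $\mathcal Q^N$ thus a.s.\ solves the martingale problem of \eqref{sde} with initial law $g_0$. By Proposition \ref{prop:sde}, it is the law of the nonlinear process.

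\step3 Assume exchangeability. Given the initial data, $H(F_t|R_t)\le C$. Apply superadditivity over $\lfloor N/k\rfloor$ disjoint blocks, and then Pinsker's inequality. This shows that $w^N_{t,k}$ is within $C_kN^{-1/2}$ in $L^1$ of $\E\bigotimes_{i\le k}m_i\rho_t^{a_i}$, where the densities $\rho^{a_i}_t$ are associated with $u^N$. By Lemma \ref{lem:gauss}, these functions are tight and bounded in $W^{1,1}$, hence relatively compact in $L^1$. Step 2 identifies their limit as $w_t^{\otimes k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:opt}]
We keep a general $\nu$, on which constants may depend. For $x=(x^1,x^2)$, let $f(x)=(x^1+x^2)/\sqrt2$. The density $w_t$ is centered and has Gaussian tails. We have
\[
T(f^2)(x,y)=\frac{(x^1-y^1)^2-(x^2-y^2)^2}{|x-y|^2},
\]
whose integral against $w_0\otimes w_0$ is positive. By \eqref{weak}, for some small $t>0$,
\[
\alpha:=\la w_t,f^2\ra-\la w_0,f^2\ra-2\nu t>0 .
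\]
The drifts in \eqref{ps} sum to zero. So $\E(\sum_if(X_i(t)))^2=N(\la w_0,f^2\ra+2\nu t)$. By Theorem \ref{th:main} and the entropy inequality, $\E f(X_1(t))^2\to\la w_t,f^2\ra$. Therefore
\[
(N-1)\,\E\big[f(X_1(t))f(X_2(t))\big]\longrightarrow-\alpha .
\]
Consider
\[
\Phi=-\frac1k\sum_{i\ne j\le k}f(x_i)f(x_j)=\frac1k\sum_{i\le k}f(x_i)^2-\Big(\frac1{\sqrt k}\sum_{i\le k}f(x_i)\Big)^2 .
\]
Under $w_t^{\otimes k}$, the variable $\Phi$ is centered and has exponential tails, uniformly in $k$. So its log-Laplace transform is at most $C\lambda^2$ for $0\le\lambda\le c$. Under $G^N_{t,k}$, its mean is at least $\alpha k/4N$ when $k\ge2$ and $N$ is large. The entropy inequality gives
\[
H(G^N_{t,k}|g_t^{\otimes k})\ge\lambda\alpha k/4N-C\lambda^2,
\]
and we take for $\lambda$ a small multiple of $k/N$.
\end{proof}

\end{document}
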